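\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Eb}{\mathsf{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Current statistics in driven lattice gases without integrability:\\ universality of the KPZ amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the diffusion coefficient of the total current in a driven lattice gas on a ring of $N$ sites equals $\big(\frac{\sqrt\pi}{4}\sigma^3|j''|+o(1)\big)N^{3/2}$, where $\sigma^2$ is the compressibility and $j$ is the current--density relation. This is the Kardar-Parisi-Zhang scaling prediction, including its universal constant, which was obtained earlier from exactly solvable models. The theorem covers every locally irreducible, translation invariant, finite range dynamics with bounded occupation numbers and product stationary measures. The asymmetry is fixed, and no integrability, attractiveness or gradient condition is assumed. The proof combines a monotone deformation of the dynamics, a determinantal identity for two interfaces, and analytic continuation in the deformation parameter.
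\end{abstract}

\section{Introduction}

Growing interfaces and one-dimensional driven particle systems with one conserved quantity are expected to share the large scale fluctuations of the Kardar-Parisi-Zhang (KPZ) equation \cite{KPZ}. The scaling theory of this universality class predicts amplitudes as well as exponents. According to \cite{AF,KMH}, the microscopic rules enter only through two numbers that can be read off the stationary state: the compressibility $\sigma^2$ and the curvature $j''$ of the current--density relation. All other constants should be universal.

The simplest such constant appears on a ring of $N$ sites. At large times the variance of the total displacement of the particles grows like $\Delta t$, and the prediction is that $\Delta\simeq\kappa_{KPZ}\,\sigma^3|j''|N^{3/2}$ for large $N$. Derrida, Evans and Mukamel \cite{DEM} computed $\Delta$ for the totally asymmetric simple exclusion process (TASEP). Their formula gives $\kappa_{KPZ}=\sqrt\pi/4$. The same value was found for the partially asymmetric process (ASEP) \cite{DM}, and by Trofimova and Povolotsky \cite{TP} for the $q$-boson zero range process. It is the second order coefficient of the Derrida--Lebowitz function \cite{DL}, whose universality was conjectured and tested numerically in \cite{DA}. For the KPZ equation on a large torus, the order of magnitude of the diffusion coefficient was proved in \cite{DGK}. The relaxation regime of the periodic TASEP and ASEP is now also understood in detail \cite{BL,BLL,ACS}.

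All these results rest on a special structure: the matrix product ansatz, the Bethe ansatz or the Cole--Hopf transformation. What is known without such a structure mostly concerns the infinite line. There are superdiffusive lower bounds \cite{LQSY}, the KPZ exponent in the Laplace transform sense for finite range exclusion \cite{QV}, and the exponent for a class of concave zero range processes \cite{BKS}. Weakly asymmetric limits are known in much greater generality \cite{GJ,GJS}. We know of no proof in the literature of the law $\Delta\simeq\kappa_{KPZ}\sigma^3|j''|N^{3/2}$ for a general class of lattice gases at fixed asymmetry.

Here we prove this law for all locally irreducible finite range lattice gases with bounded occupation numbers and product stationary measures. It follows that a formula for $\Delta$ in terms of two stationary states, noticed in \cite{TP}, holds throughout the class. Its authors had asked whether it has a meaning beyond their model.

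The proof has three steps. First we add to the generator a reversible part $\kappa S$. For large $\kappa$ this makes the process monotone for a coarse grained order. Next, for these $\kappa$, we test the equation for the corrector against two approximations of the functional $h\mapsto\Eb\min(h-g)$, where $g$ is a Brownian bridge. One approximation is built from $2\times2$ Karlin--McGregor determinants \cite{KM}, and the other is smooth. Monotonicity forces the two errors to have opposite signs, which determines the limit. Finally, the diffusion coefficient is analytic in $\kappa$, with bounds uniform in $N$, so the limit extends to $\kappa=0$.

Several ingredients come from earlier work. The functional $\Eb\min(h-g)$ occurs in the description of the TASEP by Mallick and Prolhac \cite{MP}, and its positive temperature version is the corrector used in \cite{DGK}. Dynamics with different reversible parts were compared in \cite{Seth,QV,QS}. Gr\"afner, Gubinelli and Perkowski \cite{GGP} combine such a comparison with a monotonicity condition to single out the KPZ fixed point among weak solutions of the inviscid Burgers equation. The analytic dependence of an effective diffusivity on the molecular one is classical in homogenization \cite{AM}. Lemma \ref{lem:BG} below is a form of the second order Boltzmann--Gibbs principle \cite{GJ}, with monotonicity in place of a spectral gap.

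Section 2 defines the models and states the main result. Section 3 translates it into the language of interfaces and introduces the corrector. Section 4 contains the relations valid at finite $N$, and Section 5 the limit $N\to\infty$. We conclude in Section 6. The proof of Lemma \ref{lem:BG} is given in the appendix.

\section{Driven lattice gases: model, stationary state and results}

\subsection{Dynamics and observables}

A configuration $\eta$ assigns to each site $i\in\mathbb Z/N\mathbb Z$ an occupation number $\eta_i\in\{0,\dots,K\}$, with $\sum_i\eta_i=p$. Fix a range $R\ge2$ and rates $u(\alpha,\alpha')\ge0$, indexed by words $\alpha,\alpha'\in\{0,\dots,K\}^R$ with equal sums. For each $i$, the word $\alpha=(\eta_i,\dots,\eta_{i+R-1})$ is replaced by $\alpha'$ at rate $u(\alpha,\alpha')$. We write $L_i$ for the generator of these moves and $L=\sum_iL_i$. Jumps of any bounded length, simultaneous jumps, and rates that depend on the surroundings are all of this form.

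We make two assumptions.
\begin{itemize}
\item[(A1)] There are weights $f(0),\dots,f(K)>0$ such that, for all large $N$ and all $p$, the measure
\[
\nu(\eta)=\frac1{Z(N,p)}\prod_{i=1}^Nf(\eta_i)
\]
is stationary.
\item[(A2)] There is $R'$ such that any transfer of a particle between two neighbouring sites can be achieved by a sequence of moves of positive rate, or reversals of such moves, acting within distance $R'$ of these sites.
\end{itemize}
Together they make the process irreducible for large $N$.

The displacement in a move is $\sum_ll(\alpha'_l-\alpha_l)$. Let $Y_t$ be the total displacement up to time $t$. Its first two scaled cumulants are
\[
J=\lim_{t\to\infty}\frac{\E Y_t}{t},\qquad \Delta=\Delta(N,p)=\lim_{t\to\infty}\frac{\operatorname{Var}Y_t}{t}.
\]

\subsection{Stationary state and the diffusion coefficient}

The local current is $w(\alpha)=\sum_{\alpha'}u(\alpha,\alpha')\sum_ll(\alpha'_l-\alpha_l)$. We put $w_i=w(\eta_i,\dots,\eta_{i+R-1})$, so that $j_N:=J/N=\E w_1$, where $\E$ is the expectation under $\nu$.

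For $0<\rho<K$ consider the product measure with marginals proportional to $f(n)z^n$, where $z$ is chosen to make the mean equal to $\rho$. Let $\sigma^2(\rho)$ be the variance of $\eta_1$ and $j(\rho)$ the mean of $w_1$ under this measure. We shall use the standard expansion of canonical averages, a consequence of the Edgeworth expansion (see \cite[Appendix 2]{KL}):
\begin{equation}\label{EE}
\E[w_1\mid\eta_1+\dots+\eta_\ell=n]=j(n/\ell)-\frac{(\sigma^2j'')(n/\ell)}{2\ell}+o(1/\ell),
\end{equation}
uniformly for $n/\ell$ in compact subsets of $(0,K)$.

\medskip\noindent\textbf{Result 1.} \emph{Assume \textup{(A1)} and \textup{(A2)}. If $N\to\infty$ and $p/N\to\rho\in(0,K)$, then}
\begin{equation}\label{main}
\lim_{N\to\infty}\frac{\Delta(N,p)}{N^{3/2}}=\frac{\sqrt\pi}{4}\,\sigma(\rho)^3\,|j''(\rho)|.
\end{equation}

For the TASEP, $\sigma^2=j=\rho(1-\rho)$, and \eqref{main} is the result of \cite{DEM}. Here are some other members of the class.
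\begin{itemize}
\item Exclusion processes with any finite range jump law whose support generates $\mathbb Z$.
\item The exclusion process in which a particle hops from $i$ to $i+1$ at rate $1+a(\eta_{i-1}+\eta_{i+2})$, with $a>-1/2$. Here $j=\rho(1-\rho)(1+2a\rho)$, and $j''$ may change sign.
\item The process with $K=2$ in which a particle hops from a site with $a$ particles to its right neighbour with $b$ particles at rate $r_{ab}>0$, where $r_{20}=r_{10}+r_{21}$. Here $f=(1,1,r_{11}/r_{20})$. For $r_{11}>r_{20}$ the process is not attractive and $f$ is not log-concave.
\end{itemize}
Any finite range conservative dynamics that is reversible for $\nu$ may be added to each of these.

\section{Interface picture and KPZ universality}

\subsection{Scaling hypothesis and finite size corrections}

Let $\Omega$ be the set of integer sequences $H=(H_i)_{i\in\mathbb Z}$ with
\[
H_{i+N}=H_i-p,\qquad \eta_i=H_{i-1}-H_i\in\{0,\dots,K\}.
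\]
All changes of heights are made periodically. When a particle crosses the bond $(i,i+1)$ to the right, $H_i$ grows by one. Thus the lattice gas drives an interface, and the mean height $y=N^{-1}\sum_{i=1}^NH_i$ grows by $Y_t/N$ in time $t$.

The two invariants of \cite{AF,KMH} are the roughness amplitude $A=\sigma^2$ and the non-linearity $\lambda=j''$. In these terms Result 1 says that the height has diffusion coefficient $\frac{\sqrt\pi}4A^{3/2}|\lambda|N^{-1/2}+o(N^{-1/2})$, which is the scaling hypothesis discussed in \cite{TP}. It also gives the following extension of their formula. Let $j_{2N}$ denote the mean current per site with $2N$ sites and $2p$ particles.

\medskip\noindent\textbf{Result 2.} \emph{Under the assumptions of Result 1,}
\[
\frac{\Delta}{N^2}=\frac{Z(2N,2p)}{Z(N,p)^2}\,|j_N-j_{2N}|+o(N^{-1/2}).
\]

Indeed, the local limit theorem gives $Z(2N,2p)/Z(N,p)^2\sim\sigma\sqrt{\pi N}$, and \eqref{EE} gives $j_N-j_{2N}=-\sigma^2j''/(4N)+o(1/N)$.

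The rest of the paper proves Result 1. Reflection of the lattice preserves the class of models and $\Delta$, and changes the sign of $j$. We may therefore assume
\begin{equation}\label{sign}
j''(\rho)\ge0 .
\end{equation}
We write $\rho_N=p/N$, $\sigma=\sigma(\rho)$ and $j''=j''(\rho)$, and take $N$ large.

\subsection{The corrector}

We regard $\nu$ also as a measure on $\Omega$, by $\nu(H)=\nu(\eta)$. The symbol $\E$ is applied to functions invariant under $H\mapsto H+1$, that is, to functions of $\eta$. A \emph{height functional} is a function $F$ on $\Omega$ with $F(H+1)=F(H)+1$. Its centred part
\[
F^\circ=F-y-\E(F-y)
\]
is a function of $\eta$.

Let $\cA$ generate a jump process on $\Omega$ that commutes with $H\mapsto H+1$ and preserves $\nu$. Its adjoint $\cA^*$ with respect to $\nu$ generates the time reversed process. If $F$ and $G$ are height functionals or functions of $\eta$, put
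\[
\Gamma_{\cA}(F,G)=\E\sum_{H'\ne H}\cA(H,H')\,\big(F(H')-F(H)\big)\big(G(H')-G(H)\big).
\]
Stationarity gives
\begin{equation}\label{green}
\Gamma_{\cA}(F,G)=-\E\big[G\,(\cA+\cA^*)F\big]\quad\text{if $G$ is a function of $\eta$.}
\end{equation}
If the $\eta$-process is irreducible, there is a height functional $\chi$, unique up to a constant, for which $\cA\chi$ is constant. We call it the \emph{corrector}. Then $\chi(H_t)-t\,\cA\chi$ is a martingale and $\chi-y$ is bounded, so $y$ has diffusion coefficient $\Gamma_{\cA}(\chi,\chi)$. In particular $\Delta=N^2\Gamma_L(\chi,\chi)$ when $\cA=L$.

\begin{lemma}\label{lem:dual}
For every height functional $\psi$,
\[
\Gamma_{\cA}(\chi,\chi)=\Gamma_{\cA}(y,y)-2\,\E[\chi^\circ\cA^*\psi]-2\,\E[\psi^\circ\cA y].
\]
\end{lemma}

\begin{proof}
We have $\cA\chi^\circ=\mathrm{const}-\cA y$. Expanding $\chi=y+\chi^\circ+\mathrm{const}$ and using \eqref{green} gives $\Gamma_{\cA}(\chi,\chi)=\Gamma_{\cA}(y,y)-2\E[\chi^\circ\cA^*y]$. Now substitute $\cA^*y=\cA^*\psi-\cA^*\psi^\circ$ and note that $\E[\chi^\circ\cA^*\psi^\circ]=\E[\psi^\circ\cA\chi^\circ]=-\E[\psi^\circ\cA y]$.
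\end{proof}

\section{Relations on a finite ring}

\subsection{Blocks and a coarse grained order}

Let $f_\ell$ be the $\ell$-fold convolution of $f$, so that $Z(N,p)=f_N(p)$. Odlyzko and Richmond \cite{OR} proved that high convolution powers of a finitely supported nonnegative sequence are log-concave, provided its first two and last two terms are positive. So $f_\ell$ is log-concave for all large $\ell$.

We need strict log-concavity on the support. For log-concave $a,b$ with supports $[0,d]$, $[0,d']$ and $s=a*b$, the Cauchy--Binet formula gives a sum of nonnegative terms,
\[
s_k^2-s_{k-1}s_{k+1}=\sum_{i\le l}(a_ia_l-a_{i-1}a_{l+1})(b_{k-i}b_{k-l}-b_{k-i+1}b_{k-l-1}).
\]
Let $0\le k\le d+d'$. If $a=b$, one of the terms $(i,l)=(0,k)$ and $(k-d,d)$ is positive. If $a$ is strictly log-concave and $d\ge d'$, one of the terms $i=l=k$ and $i=l=k-d'$ is positive. Writing $f_\ell=(f_{\ell_1}*f_{\ell_1})*f_{\ell_2}$, we can therefore fix $m\ge R$ such that $f_\ell$ is strictly log-concave for all $\ell\ge m$.

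Starting from site $1$, divide the ring into $M=\lfloor N/m\rfloor$ consecutive \emph{blocks} of length $m$ or $m+1$. \emph{Boundary} $b$ is the bond between blocks $b$ and $b+1$. A function is \emph{coarse} if it depends only on the heights at the boundaries. Constants $c,C>0$ do not depend on $N$.

A \emph{window} $W$ is a set of consecutive blocks. The \emph{fibre} of $W$ through $H$ consists of the configurations that differ from $H$ only strictly inside $W$. We write $\Pi_W$, $\Cov_W$ and $\osc_W$ for the $\nu$-average, the covariance and the oscillation over this fibre. The operator $I_W=\prod_{k\in W}\Pi_{\{k\}}$ averages over the interiors of the blocks of $W$ and keeps all boundary heights fixed.

Call $(H,H')$ an \emph{elementary pair at $b$} if $H'$ is obtained from $H$ by raising the height at boundary $b$ by one and choosing the interiors of blocks $b$ and $b+1$ arbitrarily. A function $F$ is \emph{increasing} if $F(H')\ge F(H)$ for all elementary pairs.

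If two sets of boundary heights are ordered, one can pass from the lower to the upper by admissible unit raises. Indeed, among the boundaries that are still too low, one that minimizes $H_i+\rho_Ni$ can be raised, because $0<\rho_N<K$. So for coarse functions, increasing has its usual meaning.

\begin{lemma}\label{lem:strict}
Let $\cF$ and $\cF'$ be fibres of a window, where $\cF'$ has one end of the window higher by one.

\textup{(a)} The laws of the block masses in $\cF$ and $\cF'$ can be coupled so that they differ by one particle, and every such pair of mass vectors has positive probability. In this coupling the boundary heights are ordered.

\textup{(b)} If the window has at most four blocks and $F,G$ are increasing functions of its boundary heights, the two ends included, then
\[
\E_{\cF'}F-\E_{\cF}F\ge c\osc_{\cF\cup\cF'}F,\qquad \Cov_{\cF}(F,G)\ge c\osc_{\cF}F\,\osc_{\cF}G.
\]
\end{lemma}

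\begin{proof}
(a) This is a strict form of Efron's monotonicity \cite{Efron}. We use induction on the number of blocks. Let $\pi_n$ be the law of the mass of the first block when the total mass is $n$. By strict log-concavity, $\pi_{n+1}/\pi_n$ is strictly increasing on the union of the two supports. Hence
\[
\pi_n[0,x]-\pi_{n+1}[0,x]\ge0,
\]
with strict inequality whenever $\pi_n(x)\pi_{n+1}(x+1)>0$. Exchanging the first block with the union of the others gives $\pi_{n+1}[0,x]-\pi_n[0,x-1]\ge0$, with strict inequality whenever $\pi_n(x)\pi_{n+1}(x)>0$. Take these two numbers as the probabilities of $x\to x+1$ and $x\to x$. They have the correct marginals. In the first case couple the other blocks identically, and in the second use the induction hypothesis.

(b) By (a), the first difference is a positive combination of the increments of $F$ along the edges of a connected graph. So it is positive unless $F$ is constant on $\cF\cup\cF'$.

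For the covariance, condition on the height at the first inner boundary. The conditional covariances are nonnegative by induction. If $F$ and $G$ are not constant on $\cF$, then by the first statement their conditional means are non-constant increasing functions of one variable. These have positive covariance.

The constants are uniform by compactness, since there are finitely many fibres up to a vertical shift.
\end{proof}

A \emph{box} is a window of any length, and $|B|$ is its number of sites. We write $n_B$ for its mass and $d_B=(n_B-\rho_N|B|)/\sqrt{|B|}$.

\begin{lemma}\label{lem:reg}
Let $F$ be an increasing height functional.

\textup{(a)} If $V\subset V'$ are windows with two to six blocks, then $\osc_VF\le C\osc_VI_{V'}F$.

\textup{(b)} $|F(H)-F(H')|\le\max_i|H_i-H'_i|+1$.

\textup{(c)} Partition the ring into at least two boxes, and let $B^+$ be the box following $B$. Let $\bar F$ be the average of $F$ given the heights at the ends of the boxes. Let $\nabla_B\bar F$ be its increment when a particle moves from $B$ to $B^+$, or zero if this is impossible. Then $\nabla_B\bar F\ge0$ and
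\[
\sum_B\E\big[(1+d_B^2+d_{B^+}^2)\nabla_B\bar F\big]\le C\,\E'\big(1+\max_Bd_B^2\big)^2,
\]
where $\E'$ refers to the ring with $p-1$ particles.

\textup{(d)} $\sum_V\E\osc_VF\le C$, where the sum runs over all windows with at most six blocks.
\end{lemma}

\begin{proof}
(a) An increment of $I_{V'}F$ at an inner boundary of $V$ is an average, with weights bounded below, of the nonnegative increments of $F$ over elementary pairs. So each of the latter is at most $C\osc_VI_{V'}F$. It remains to see that elementary pairs connect the fibre. They connect all sets of boundary heights. A block with more than one interior state is neither empty nor full. It can therefore exchange a particle with a neighbour in $V$ and reverse the exchange, which changes its interior arbitrarily.

(b) If $H\le H'$, then a chain of elementary pairs leads from $H$ to $H'+1$, because every boundary is raised. Thus $F(H)\le F(H')+1$, and (b) follows by vertical shifts.

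(c) The sign follows from Lemma \ref{lem:strict}(a) applied in $B$ and $B^+$. Fix box masses $\zeta$ with total $p-1$, and carry an extra particle once round the ring, skipping full boxes. The heights increase, and in total by one. Hence $\sum_B\nabla_B\bar F(\zeta+\delta_B)\le1$.

Removing a particle shows that $(n+1)f_\ell(n+1)\le C\ell f_\ell(n)$. The same argument for holes gives $Z(N,p-1)\le CZ(N,p)$. So the probability of $\zeta+\delta_B$ under $\E$ is at most $C|B|/(\zeta_B+1)\le C(1+d_B^2)$ times that of $\zeta$ under $\E'$. This proves (c).

(d) By (a), $\E\osc_VF$ is at most $C$ times the sum of the mean coarse increments at the boundaries of $V$. Apply (c) with the blocks as boxes.
\end{proof}

\subsection{A monotone deformation}

Let $W$ be a window of four blocks, and let $W^+$ be $W$ with one more block on each side. Let $Y_W$ be the sum of the heights at the three inner boundaries of $W$. Define
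\begin{equation}\label{kW}
k_WF=\Pi_W\tilde F+\varepsilon\,(Y_W-\Pi_WY_W)\Cov_W(Y_W,\tilde F),\qquad\tilde F=I_{W^+}F.
\end{equation}
For small $\varepsilon>0$ this is a Markov kernel, reversible for $\nu$. We put
\[
S=\sum_W(k_W-1),\qquad L_\kappa=L+\kappa S.
\]
Let $\chi_\kappa$ be the corrector of $L_\kappa$, and let $\cD_N(\kappa)=\Gamma_{L_\kappa}(\chi_\kappa,\chi_\kappa)$. Then $\Delta=N^2\cD_N(0)$.

Write $L=\sum_kL^{(k)}$, where $L^{(k)}$ is the sum of the $L_i$ with $i$ in block $k$. It acts within the fibres of $\{k,k+1\}$.

\begin{lemma}\label{lem:mono}
One can fix $\varepsilon>0$ and $\kappa_1$, independently of $N$, so that the following hold.

\textup{(a)} $\chi_\kappa$ is increasing for all $\kappa\ge\kappa_1$.

\textup{(b)} If $\psi$ and $F$ are increasing height functionals and $\psi$ is coarse, then
\[
\Gamma_S(\psi,F)\ge c\sum_W\E[\osc_W\psi\,\osc_WF].
\]
\end{lemma}

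\begin{proof}
(a) Let $F$ be an increasing height functional and $(H,H')$ an elementary pair at $b$. For any function $G$ write $\delta G=G(H')-G(H)$. We first estimate $\delta(k_WF)$. There are three cases.

If $W$ contains neither block $b$ nor block $b+1$, the two kernels can be coupled so that the result is again an elementary pair. So $\delta(k_WF)\ge0$.

If $b$ is an end of $W$, then both blocks lie in $W^+$. By Lemma \ref{lem:strict}(b),
\[
\delta(k_WF)\ge(c-C\varepsilon)\osc_{\cF\cup\cF'}\tilde F\ge0
\]
for small $\varepsilon$, where $\cF$ and $\cF'$ are the fibres through $H$ and $H'$.

If $b$ is an inner boundary of $W$, then by Lemmas \ref{lem:strict}(b) and \ref{lem:reg}(a),
\[
\delta(k_WF)=\varepsilon\Cov_W(Y_W,\tilde F)\ge c\,\varepsilon\osc_WF.
\]

Next consider $L$. For $k\notin\{b-1,b,b+1\}$, the operator $L^{(k)}$ has the same moves and rates at $H$ and $H'$, and these moves preserve elementary pairs. So $\delta(L^{(k)}F)\ge-C\delta F$. The three remaining terms contribute at least $-C\osc_WF$, where $W=\{b-1,\dots,b+2\}$. For $\kappa\ge\kappa_1$ this is compensated by the third case above. Altogether
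\[
\delta(L_\kappa F)\ge-C(1+\kappa)N\,\delta F.
\]
Thus $1+sL_\kappa$ preserves increasing height functionals for small $s>0$, and so does $e^{tL_\kappa}$ for all $t\ge0$. Take for $F$ the mean of the boundary heights. Then $e^{tL_\kappa}F-t\,L_\kappa\chi_\kappa$ converges to $\chi_\kappa+\mathrm{const}$ as $t\to\infty$, which proves (a).

(b) Since $\psi$ is coarse, the contribution of $W$ to $\Gamma_S(\psi,F)$ is
\[
2\,\E\big[\Cov_W(\psi,\tilde F)-\varepsilon\Cov_W(Y_W,\psi)\Cov_W(Y_W,\tilde F)\big].
\]
Apply Lemmas \ref{lem:strict}(b) and \ref{lem:reg}(a), with $\varepsilon$ small.
\end{proof}

Introduce the current with its constant and linear parts removed,
\[
\hat w_i=w_i-j(\rho_N)-j'(\rho_N)(\eta_i-\rho_N).
\]
We have $L_\kappa y=j(\rho_N)+N^{-1}\sum_i\hat w_i+\kappa Sy$, and a move changes $y$ by $O(1/N)$. Suppose that $\psi$ satisfies the bound in Lemma \ref{lem:reg}(d). Then \eqref{green} gives $\E[\psi^\circ Sy]=O(1/N)$, and Lemma \ref{lem:dual} becomes
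\begin{equation}\label{key}
\cD_N(\kappa)=-\frac2N\,\E\Big[\psi^\circ\sum_i\hat w_i\Big]-2\,\E[\chi_\kappa^\circ L_\kappa^*\psi]+O(1/N).
\end{equation}
Here and below, $O(\cdot)$ may depend on $\kappa$. We shall choose $\psi$ in two ways, so that the middle term has first one sign and then the other.

\subsection{An identity for two interfaces}

The adjoint of $L_i$ does not annihilate constants. Instead $L_i^*1=g(\eta_i,\dots,\eta_{i+R-1})$ for a function $g$ whose translates sum to zero on every large ring, by (A1). Put
\[
v(\alpha_1,\dots,\alpha_{R-1})=\sum_{l=1}^{R-1}g(\alpha_l,\dots,\alpha_{R-1},0,\dots,0).
\]
Compare the vanishing sums for the words $\alpha_1\dots\alpha_R$ and $\alpha_1\dots\alpha_{R-1}$, each surrounded by empty sites. This gives $g(\alpha)=v(\alpha_1,\dots,\alpha_{R-1})-v(\alpha_2,\dots,\alpha_R)$. Therefore
\begin{equation}\label{grad}
L^{(k)*}1=v^{(k)}-v^{(k+1)},
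\end{equation}
where $v^{(k)}$ is $v$ evaluated on the first $R-1$ sites of block $k$.

Let $f_{[k]}=f_\ell$, where $\ell$ is the length of block $k$. Let $\bar v_k(n)$ be the mean of $v^{(k)}$ given that the block has mass $n$. Averaging \eqref{grad} over a fibre of $\{k,k+1\}$ gives
\begin{equation}\label{conv}
(f_{[k]}\bar v_k)*f_{[k+1]}=f_{[k]}*(f_{[k+1]}\bar v_{k+1}).
\end{equation}

Now take two interfaces $H,G\in\Omega$. Let $x_-,x_+$ be the heights of $H$ at the left and right ends of block $k$, and let $z_-,z_+$ be those of $G$. If $x_->z_-$ and $x_+>z_+$, set
\begin{gather*}
\omega_k=\frac{f_{[k]}(x_--z_+)\,f_{[k]}(z_--x_+)}{f_{[k]}(x_--x_+)\,f_{[k]}(z_--z_+)},\qquad P_k=1-\omega_k,\\
P_k'=v^{(k)}(H)+v^{(k)}(G)-\omega_k\big[\bar v_k(x_--z_+)+\bar v_k(z_--x_+)\big].
\end{gather*}
Otherwise set $P_k=P'_k=0$. Thus $P_k$ is a normalized Karlin--McGregor determinant. Strict log-concavity gives three properties.
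\begin{itemize}
\item $0<P_k\le1$ whenever $x_\pm>z_\pm$.
\item $P_k$ is nondecreasing in $x_-$ and $x_+$, and strictly increasing while $0<P_k<1$.
\item $P_k=1$ when $H$ lies far enough above $G$.
\end{itemize}
Define
\begin{equation}\label{psi}
\Psi(H,G)=\prod_{k=1}^MP_k,\qquad\psi(H)=\sum_{G\in\Omega}\nu(G)\big[\Psi(H,G)-\one\{G_0\le0\}\big].
\end{equation}
The sum is finite, and $\psi$ is a coarse increasing height functional. Moreover
\begin{equation}\label{psimin}
\psi(H)=\sum_{G:\,G_0=0}\nu(G)\min_i(H_i-G_i)+O(1).
\end{equation}

\begin{lemma}\label{lem:two}
$L^*\psi=\mathrm{const}+\sum_kE_k$, where $\Pi_{\{k,k+1\}}E_k=0$ and $|E_k|\le C\osc_{\{k,k+1\}}\psi$.
\end{lemma}

\begin{proof}
Use subscripts to show on which interface an operator acts, and let
\[
\Lambda_k=\big(L_H^{(k)*}+L_G^{(k)*}\big)(P_kP_{k+1})-P'_kP_{k+1}+P_kP'_{k+1}.
\]
When we multiply by the remaining factors and sum over $k$, the terms containing $P'$ cancel in pairs. Thus
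\begin{equation}\label{twolayer}
(L_H^*+L_G^*)\Psi=\sum_k\Lambda_k\prod_{l\ne k,k+1}P_l .
\end{equation}
Sum this over $G$ with weight $\nu(G)$. The term $\sum_G\nu(G)L_G^*\Psi$ does not depend on $H$, because $\nu$ is invariant and $\Psi(H,\cdot)-\one\{G_0\le0\}$ has finite support. This gives the decomposition, with
\[
E_k=\sum_G\nu(G)\,\Lambda_k\prod_{l\ne k,k+1}P_l.
\]

Fix a fibre of $\{k,k+1\}$ for $H$ and one for $G$. The product over $l\ne k,k+1$ is a nonnegative constant on this pair of fibres. We may assume that $H>G$ at both ends of the window, since otherwise $\Lambda_k=0$.

\emph{The mean of $\Lambda_k$ over the pair of fibres is zero.} The first term has mean zero because $L^{(k)}1=0$. For a sequence $a$, let
\[
\det[a]=a(x_--x_+)\,a(z_--z_+)-a(x_--z_+)\,a(z_--x_+).
\]
Sum $P_k$ and $P'_k$ over the block interiors, with the weights $\prod f$ of both interfaces. The results are $\det[f_{[k]}]$ and $\partial_s\det[f_{[k]}(1+s\bar v_k)]$ at $s=0$. Both vanish if $x_--x_+$ or $z_--z_+$ lies outside the support of $f_{[k]}$. So we may sum over all ordered pairs of heights at boundary $k$. By the Cauchy--Binet formula, this turns $\det[a]\det[a']$ into $\det[a*a']$. By \eqref{conv}, $P'_kP_{k+1}$ and $P_kP'_{k+1}$ therefore have the same mean.

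\emph{Domination.} Let $\bar\Lambda$ and $\bar P$ be the averages of $\Lambda_k$ and $P_kP_{k+1}$ over the fibre of $G$. We have just shown that $\bar\Lambda$ has mean zero on the fibre of $H$. We claim that $\bar\Lambda=0$ whenever $\bar P$ is constant on that fibre.

This is clear if the fibre is a single point. Otherwise the height $x$ of $H$ at boundary $k$ takes at least two values. If $\bar P$ is constant, then by monotonicity $P_kP_{k+1}$ is independent of $x$ for each $G$. It is positive at the largest $x$, since that value exceeds all possible heights of $G$ at boundary $k$. By strict monotonicity, $P_k=P_{k+1}=1$ on the pair of fibres. Then $\Lambda_k=0$ by \eqref{grad}, and the claim follows.

Up to a vertical shift, there are only finitely many pairs of fibres on which $\Lambda_k\not\equiv0$. Hence $|\bar\Lambda|\le C\osc\bar P$. Each $\bar P$ is increasing in $x$, so these oscillations add up when we sum over the fibres of $G$. Their weighted sum is $\osc_{\{k,k+1\}}\psi$.
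\end{proof}

\begin{lemma}\label{lem:lower}
There is $\kappa_0\ge\kappa_1$ such that, for $\kappa\ge\kappa_0$ and $\psi$ as in \eqref{psi},
\[
\cD_N(\kappa)\ge-\frac2N\,\E\Big[\psi^\circ\sum_i\hat w_i\Big]-O(1/N).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:two} and \eqref{green}, the middle term of \eqref{key} equals $\kappa\Gamma_S(\psi,\chi_\kappa^\circ)-2\sum_k\E[E_k\chi_\kappa^\circ]$. The local increments of $\chi_\kappa^\circ$ and $\chi_\kappa$ differ by $O(1/N)$. So by Lemmas \ref{lem:reg}(d), \ref{lem:mono} and \ref{lem:two}, this term is at least
\[
(c\kappa-C)\sum_W\E[\osc_W\psi\,\osc_W\chi_\kappa]-O(1/N),
\]
with $c$ and $C$ independent of $\kappa$. Take $\kappa_0\ge C/c$.
\end{proof}

\section{Asymptotic analysis}

\subsection{The quadratic part of the current}

Let $\T=\mathbb R/\mathbb Z$. To $H$ we associate the piecewise linear function $h\in C(\T)$ with
\[
h(i/N)=\frac{H_i+\rho_Ni}{\sigma\sqrt N}.
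\]
Under $\nu$, the function $h-\int h$ converges in law to a standard Brownian bridge minus its mean. We denote expectation over this rotation invariant law by $\Eb$.

Given the unordered values of the $\eta_i$, their order is uniformly random. So the maximal inequality for sampling without replacement \cite{Serf} applies: partial sums of $\eta_i-\rho_N$ over an interval of length $\ell$, divided by $\sqrt\ell$, have uniformly Gaussian tails, and so does their maximum.

Let $F_N$ be increasing height functionals. By Lemma \ref{lem:reg}(b),
\[
|F_N^\circ|\le C\sqrt N(1+\osc h).
\]
By the same lemma and a diagonal argument, there is a subsequence along which $F_N^\circ/(\sigma\sqrt N)\to F^\circ(h)$ whenever the rescaled interfaces converge uniformly to $h$. The limit satisfies $\Eb F^\circ=0$. The function $F=F^\circ+\int h$ is increasing on $C(\T)$ and commutes with the addition of constants, so it is $1$-Lipschitz.

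A Lipschitz function on a separable Banach space is G\^ateaux differentiable almost everywhere for any nondegenerate Gaussian measure \cite{Phelps}. Hence, almost surely,
\begin{equation}\label{DF}
DF^\circ(h)=\mu_h-dx,\qquad\text{where $\mu_h$ is a probability measure on }\T.
\end{equation}

For a smooth function $e$ on $\T$, let $e_k$ be its average over the $k$-th dyadic interval of length $2^{-r}$. Let $\delta_kh$ be the increment of $h$ over that interval, and set
\[
q_r(e,h)=\sum_{k=1}^{2^r}e_k\big(2^r(\delta_kh)^2-1\big).
\]

\begin{lemma}\label{lem:BG}
Let $\alpha$ be a function on $C(\T)$ that is invariant under the addition of constants and Lipschitz for the $L^1$ norm. Let $\Phi_N$ be either $\alpha(h)$, or $\alpha(h)F_N^\circ/(\sigma\sqrt N)$ with $\alpha$ bounded and $F_N$ a convergent sequence as above. Let $\Phi$ be the limit of $\Phi_N$. Then
\[
\lim_{N\to\infty}\E\Big[\Phi_N\sum_ie(i/N)\hat w_i\Big]=\frac{\sigma^2j''}2\lim_{r\to\infty}\Eb[\Phi\,q_r(e,h)].
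\]
\end{lemma}

The proof is in the appendix. The right side can be evaluated by the Gaussian integration by parts formula $\Eb[\Phi\int\phi'\,dh]=\Eb\langle D\Phi,\phi\rangle$, valid for periodic $\phi$. Define
\[
\vartheta(x,s)=\one\{x<s\}-s,\qquad\Theta(e,h)(s)=\int_0^1e(x)\vartheta(x,s)\,dh(x).
\]
Let $\Theta_r$ be the same expression with $e$ replaced by the step function $(e_k)$, and $h$ by its dyadic linear interpolant. Summation by parts shows that $\Theta_r\to\Theta$ uniformly and $|\Theta_r|\le C\osc h$. Also $\int\Theta_r'\,dh=\sum_ke_k2^r(\delta_kh)^2$. Integrating by parts in the finitely many variables $\delta_kh$ gives
\[
\Eb\Big[\Phi\int\Theta_r'\,dh\Big]=\Eb\langle D\Phi,\Theta_r\rangle+(1-2^{-r})\sum_ke_k\,\Eb\Phi.
\]
Therefore
\begin{equation}\label{ibp}
\lim_{r\to\infty}\Eb[\Phi\,q_r(e,h)]=\Eb\langle D\Phi,\Theta(e,h)\rangle-\Eb\Phi\int e .
\end{equation}
For $e=1$ and $\Eb\Phi=0$, the right side is $\Eb\langle D\Phi,h\rangle$.

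\subsection{The lower bound}

Fix a real $\kappa\ge\kappa_0$. Let $h$ and $g$ be independent centred bridges, and let $X=h-g$. By \eqref{psimin}, the functional \eqref{psi} has the limit $\Eb_g\min X+\mathrm{const}$. Its derivative is $\Eb_g\delta_{x^*}$, where $x^*$ is the almost surely unique minimizer of $X$.

The substitution $(h,g)\mapsto(-g,-h)$ preserves $X$ and the joint law. The maximum of a standard bridge has mean $\sqrt{\pi/8}$. Hence
\[
\Eb\,h(x^*)=\tfrac12\Eb\min X=-\tfrac12\sqrt2\sqrt{\pi/8}=-\frac{\sqrt\pi}4 .
\]
Lemmas \ref{lem:lower} and \ref{lem:BG} and formula \eqref{ibp} now give
\begin{equation}\label{liminf}
\liminf_{N\to\infty}\sqrt N\,\cD_N(\kappa)\ge\frac{\sqrt\pi}4\sigma^3j''.
\end{equation}

\subsection{The upper bound}

Keep $\kappa\ge\kappa_0$ fixed. Pass to a subsequence that realizes $\limsup\sqrt N\cD_N(\kappa)$ and along which $\chi_\kappa^\circ/(\sigma\sqrt N)$ has a limit $\chi^\circ$. This limit satisfies \eqref{DF}.

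We now use a smooth version of the minimum. Fix $\beta>0$, and let $T$ be convolution with the Fej\'er kernel $k_n$. Put
\[
\mathfrak m(X)=-\frac1\beta\log\int e^{-\beta TX},\qquad\varrho=\frac{e^{-\beta TX}}{\int e^{-\beta TX}},\qquad\varphi(h)=\Eb_g\,\mathfrak m(h-g).
\]
We denote functional derivatives by subscripts. Then $\mathfrak m_x=(T\varrho)(x)$ and $\varphi_x=\Eb_g(T\varrho)(x)$. These are trigonometric polynomials in $x$ with integral one. Their coefficients are smooth functions of finitely many Fourier modes, bounded together with all their derivatives. We apply \eqref{key} to the height functional $\psi_N(H)=\sigma\sqrt N\varphi(h)$, whose local increments are $O(1/N)$.

\emph{Step 1: the action of the generator.} Write $L_\kappa^*=-L+(L+L^*+\kappa S)$. By \eqref{green} and Lemma \ref{lem:reg}(d), the part in brackets contributes $O(1/N)$ to \eqref{key}. Taylor's formula gives
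\[
L\psi_N=\frac1N\sum_i\varphi_{i/N}\,w_i+\frac1{N^2}\sum_i\partial_x\varphi_{i/N}\,\tilde w_i+O(N^{-3/2}),
\]
where $\tilde w$ is a bounded local function. By exchangeability, $\sum_ie(i/N)\tilde w_i$ has $L^2$ norm $O(\sqrt N)$ whenever $\sum_ie(i/N)=0$. So the second sum is $O(N^{-3/2})$ in $L^2$.

Rotation invariance of $\varphi$ gives $\int\varphi_x\,dh(x)=0$. Expanding $\varphi_x$ on each lattice interval, we deduce in the same way that $N^{-1}\sum_i\varphi_{i/N}(\eta_i-\rho_N)=O(N^{-3/2})$ in $L^2$. Thus
\[
L\psi_N=j(\rho_N)+\frac1N\sum_i\varphi_{i/N}\hat w_i+O(N^{-3/2})\quad\text{in }L^2 .
\]
The function $\chi_\kappa^\circ$ has mean zero and $L^2$ norm $O(\sqrt N)$. So \eqref{key}, Lemma \ref{lem:BG} and \eqref{ibp} give
\begin{equation}\label{upper1}
\limsup_{N\to\infty}\sqrt N\,\cD_N(\kappa)=\sigma^3j''\big(\mathcal I-\Eb\langle D\varphi,h\rangle\big),\qquad\mathcal I=\lim_{r\to\infty}\Eb\big[\chi^\circ(h)\,q_r(T\varrho,h)\big].
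\end{equation}

\emph{Step 2: subtracting the second interface.} Fix $h$. Apply \eqref{ibp} in the variable $g$ to each Fourier coefficient of $T\varrho$, and integrate by parts once more. This gives
\[
\lim_{r\to\infty}\E_g\,q_r(T\varrho,g)=\Eb_g\iiint\mathfrak m_{xss'}\,\vartheta(x,s)\vartheta(x,s')\,dx\,ds\,ds'-1,
\]
where the expectation on the left is also over the bridge $g$. The convergence is bounded uniformly in $h$.

The kernel $\mathfrak m_{xss'}$ is symmetric and has integral zero in each variable. On the other hand,
\[
\vartheta(x,s)\vartheta(x,s')=\one\{x<s,\,x<s'\}-s'\one\{x<s\}-s\one\{x<s'\}+ss'.
\]
After symmetrization this is a sum of functions each of which is independent of at least one variable. So the triple integral vanishes, and the limit does not depend on $h$. Since $\Eb\chi^\circ=0$, we may subtract $q_r(T\varrho,g)$ in the definition of $\mathcal I$.

Let $V=h+g$, which is independent of $X$. Then
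\[
q_r(T\varrho,h)-q_r(T\varrho,g)=\sum_k(T\varrho)_k\,2^r\,\delta_kX\,\delta_kV.
\]
This is linear in $V$. We integrate by parts in $V$ for fixed $X$. Since $V$ is $\sqrt2$ times a bridge and $h=(V+X)/2$, we obtain
\begin{equation}\label{I}
\mathcal I=\Eb\big\langle D\chi^\circ(h),\Theta(T\varrho,X)\big\rangle .
\end{equation}

\emph{Step 3: removing the smoothing.} For $0\le s\le1$,
\[
\int_0^sT\varrho\,dX-\int_0^s\varrho\,d(TX)=\int_{-1/2}^{1/2}k_n(a)\Big(\int_{-a}^0-\int_{s-a}^s\Big)\varrho(x)\,d_xX(x+a)\,da .
\]
Let $\|X\|$ be the H\"older norm of exponent $2/5$. Then $|(TX)'|\le Cn^{3/5}\|X\|$. After integrating by parts in $x$, we see that the right side is at most
\[
C_\beta e^{C_\beta\|X\|}\int k_n(a)\big(|a|^{2/5}+n^{3/5}|a|^{7/5}\big)\,da\le C'_\beta e^{C_\beta\|X\|}n^{-2/5}.
\]
Moreover $\int_0^s\varrho\,d(TX)=-(\varrho(s)-\varrho(0))/\beta$. Thus, as $n\to\infty$, the function $\Theta(T\varrho,X)$ tends uniformly and in mean to $-(\varrho_\beta-\varrho_\beta(0))/\beta$, where $\varrho_\beta=e^{-\beta X}/\int e^{-\beta X}$. By \eqref{DF} and \eqref{I},
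\[
\lim_{n\to\infty}\mathcal I=\frac1\beta\Big(1-\Eb\int\varrho_\beta\,d\mu_h\Big)\le\frac1\beta .
\]
The inequality holds because $\mu_h$ is a positive measure. This is the point where monotonicity gives the required sign.

By the symmetry $(h,g)\mapsto(-g,-h)$, we also have $\Eb\langle D\varphi,h\rangle=\frac12\Eb\int\varrho\,TX$. As $n\to\infty$ and then $\beta\to\infty$, this tends to $\frac12\Eb\min X=-\sqrt\pi/4$. Inserting both limits in \eqref{upper1}, and using \eqref{sign} and \eqref{liminf}, we conclude that
\begin{equation}\label{large}
\lim_{N\to\infty}\sqrt N\,\cD_N(\kappa)=\frac{\sqrt\pi}4\sigma^3j''\qquad\text{for every real }\kappa\ge\kappa_0 .
\end{equation}

\subsection{Return to the original dynamics}

For complex valued $F$ write $\|F\|^2=\Gamma_L(F,\overline F)$. Every jump of $S$ is a bounded sequence of transfers between neighbouring sites. By (A2), it is therefore a bounded sequence of nearby moves of $L$ or of their reversals. The weights $\nu$ along such a path are comparable, and each move is used by a bounded number of paths. Hence
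\[
\Gamma_S(F,\overline F)\le C_0\|F\|^2
\]
with $C_0$ independent of $N$.

Let $\kappa$ be complex, with $\operatorname{Re}\kappa>-1/(2C_0)$. For every function $G$ of $\eta$, \eqref{green} gives
\begin{equation}\label{coerc}
-2\operatorname{Re}\E\big[\overline GL_\kappa G\big]=\|G\|^2+\operatorname{Re}\kappa\;\Gamma_S(G,\overline G)\ge\tfrac12\|G\|^2 .
\end{equation}
So $L_\kappa$ is invertible on functions of mean zero. Consequently $\chi_\kappa$ and
\[
\cD_N(\kappa)=\Gamma_L(\chi_\kappa,\chi_\kappa)+\kappa\,\Gamma_S(\chi_\kappa,\chi_\kappa)
\]
extend analytically to this half-plane.

The constant $L_\kappa\chi_\kappa=j_N$ does not depend on $\kappa$, because $S$ is reversible. So $G=\chi_\kappa-\chi_{\kappa_0}$ solves $L_\kappa G=-(\kappa-\kappa_0)S\chi_{\kappa_0}$. By \eqref{coerc}, \eqref{green} and the Cauchy--Schwarz inequality,
\[
\|G\|\le2C_0|\kappa-\kappa_0|\,\|\chi_{\kappa_0}\| .
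\]
By \eqref{large}, $\|\chi_{\kappa_0}\|^2\le\cD_N(\kappa_0)\le CN^{-1/2}$. Therefore
\[
\sqrt N\,|\cD_N(\kappa)|\le C(1+|\kappa|)^3
\]
throughout the half-plane, uniformly in $N$.

The analytic functions $\sqrt N\cD_N$ are thus locally bounded, and by \eqref{large} they converge to a constant on $[\kappa_0,\infty)$. By Vitali's theorem they converge to the same constant on the whole half-plane, which contains $\kappa=0$. Since $\Delta=N^2\cD_N(0)$, this proves Result 1. \qed

\section{Conclusion}

We have shown that the exponent $3/2$ and the constant $\sqrt\pi/4$, first found for the TASEP, govern the current fluctuations of all locally irreducible finite range lattice gases with bounded occupation numbers and product stationary measures, whenever $j''\ne0$. The proof uses no exact solution. It also explains the constant, which is half the expected maximum of the difference of two independent Brownian bridges.

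Several questions remain open. The proof needs bounded occupation numbers, so zero range processes, including the $q$-boson process of \cite{TP}, lie outside the theorem. It also needs the product form of the stationary measure, which makes the coarse grained weights log-concave. When $j''=0$, we obtain only $\Delta=o(N^{3/2})$ and do not identify the true order.

Finally, we have not treated the higher cumulants, which are the subject of the full conjecture of \cite{DA}. The continuation in Section 5.4 rests on the bound \eqref{coerc}. We do not have a comparable bound for the tilted generator, whose top eigenvalue is the cumulant generating function.

\appendix
\section{Proof of Lemma \ref{lem:BG}}

We treat $\Phi_N=\alpha F^\circ/(\sigma\sqrt N)$, where $F=F_N$. The case $\Phi_N=\alpha$ is simpler, since the terms containing $F$ are absent.

Split the list of blocks into two nearly equal halves, split each half again, and so on. Level $r$ consists of $2^r$ boxes, each of length comparable to $N2^{-r}$. Stop at the level $r_*$ with $2^{r_*}\le M<2^{r_*+1}$, where each box has one or two blocks.

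For a box $B$, let $e_B$ be the average of $e(i/N)$ over $B$. Let $s_B$ be $|B|$ times the mean of $\hat w_i$ given $n_B$, for any $i$ such that $\hat w_i$ depends only on sites of $B$. By exchangeability, the choice of $i$ does not matter. From \eqref{EE},
\begin{equation}\label{sB}
|s_B|\le C(1+d_B^2),\qquad s_B=\tfrac12j''(d_B^2-\sigma^2)+o(1)\quad\text{for bounded $d_B$ and }|B|\to\infty.
\end{equation}
When $n_B/|B|$ is not close to $\rho$, the first bound follows from the trivial estimate $|s_B|\le C|B|$. Let $\Sigma_r=\sum_Be_Bs_B$, summed over the boxes of level $r$.

\emph{The finest level.} For a box $B$ of level $r_*$, the function $\sum_{i\in B}e(i/N)\hat w_i-e_Bs_B$ is bounded. By exchangeability, it has mean zero on each fibre of $B\cup B^+$. Its product with $\Phi_N$ therefore has expectation at most $C\E\osc_{B\cup B^+}\Phi_N$ in absolute value. A local move changes $\alpha$ and $y/\sqrt N$ by $O(N^{-3/2})$. So by Lemma \ref{lem:reg}(d),
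\begin{equation}\label{A1}
\E\Big[\Phi_N\Big(\sum_ie(i/N)\hat w_i-\Sigma_{r_*}\Big)\Big]=O(N^{-1/2}).
\end{equation}

\emph{One step.} Let $B=B'\cup B''$ be a box of level $r\ge1$, with its two halves, and let $\ell=|B|$. The function
\[
U_B=e_{B'}s_{B'}+e_{B''}s_{B''}-e_Bs_B
\]
satisfies $\Pi_BU_B=0$ and $|U_B|\le C(1+d_{B'}^2+d_{B''}^2)$. On a fibre of $B$, the functions $\alpha$ and $y/\sqrt N$ differ from their averages by $O((\ell/N)^{3/2})$ in every $L^q$. Hence
\[
\E[\Phi_NU_B]=\frac1{\sigma\sqrt N}\,\E\big[(\Pi_B\alpha)\,\Pi_B(U_BF)\big]+O(2^{-3r/2}).
\]

On a fibre of $B$, the function $U_B$ depends only on the height $x$ between $B'$ and $B''$. Let $\pi$ be the law of $x$. Let $G(x)$ be the conditional mean of $F$, which is increasing by Lemma \ref{lem:strict}(a). Summation by parts gives
\[
\Pi_B(U_BF)=\sum_x\pi(x)\theta(x)\big(G(x+1)-G(x)\big),
\]
where
\[
\pi(x)\theta(x)=\sum_{x'>x}\pi(x')U_B(x')=-\sum_{x'\le x}\pi(x')U_B(x').
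\]

The law $\pi$ is log-concave. Its variance is at most $C\ell$, because exchangeable variables with a fixed sum are negatively correlated. By Chebyshev's inequality, some point within $C\sqrt\ell$ of the mean has probability at least $c/\sqrt\ell$. By unimodality, the mode $x_0$ then has the same two properties. For $x\ge x_0$ and $k\ge0$, log-concavity gives $\pi(x+k)/\pi(x)\le\pi(x_0+k)/\pi(x_0)$. Thus
\[
\sum_{k\ge0}\frac{\pi(x+k)}{\pi(x)}\Big(1+\frac{k^2}\ell\Big)\le C\sqrt\ell .
\]
For $x<x_0$ the same bound holds for the lower tail. Therefore
\[
|\theta|\le C\sqrt\ell\,(1+d_{B'}^2+d_{B''}^2).
\]

Now bound $|\Pi_B\alpha|$ by a constant, average over the configuration outside $B$, and sum over $B$. Lemma \ref{lem:reg}(c) for the boxes of level $r+1$ gives
\[
\big|\E[\Phi_N(\Sigma_{r+1}-\Sigma_r)]\big|\le C2^{-r/2}\,\E'\big(1+\max d^2\big)^2+C2^{-r/2}\le C2^{-r/4}.
\]
In the last step we bounded the eighth power of the maximum of $1+d^2$ by the sum of the eighth powers over the $2^{r+1}$ boxes, and used H\"older's inequality. Together with \eqref{A1}, this yields
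\[
\limsup_{N\to\infty}\Big|\E\Big[\Phi_N\Big(\sum_ie(i/N)\hat w_i-\Sigma_r\Big)\Big]\Big|\le C2^{-r/4}.
\]

\emph{A fixed level.} For fixed $r$, the boxes converge to the dyadic intervals, and $d_B^2$ converges to $\sigma^22^r(\delta_kh)^2$ jointly with $h$. By \eqref{sB} and the Gaussian tail bounds,
\[
\E[\Phi_N\Sigma_r]\to\tfrac12\sigma^2j''\,\Eb[\Phi\,q_r(e,h)].
\]
Letting $r\to\infty$ completes the proof. \qed

\end{document}
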